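\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, margin=1.3in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbf M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Singular sets of Euclidean area-minimising currents\\ need not be subanalytic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an area-minimising integral current in flat Euclidean space whose singular set consists of a straight line and a smooth curve tangent to it to infinite order. This set is not subanalytic, and not even bi-H\"older homeomorphic to a subanalytic set. We also find a special Lagrangian current with non-subanalytic singular set in dimension three, the lowest possible, and currents whose singular branches approach each other faster than any given iterated exponential.
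\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The interior singular set of an $n$-dimensional area-minimising integral current has dimension at most $n-2$ by Almgren's theorem \cite{Alm}. It is countably $(n-2)$-rectifiable \cite{DMS,KW}, and for $n=2$ it is discrete \cite{Chang,DSS}. Almgren asked how irregular it can be within these bounds, and in particular whether it can be a Cantor set \cite[Problem 5.4]{Problems}.

For smooth ambient metrics there is a great deal of freedom. Simon \cite{Simon23} prescribed an arbitrary closed subset of a linear space as the singular set of a stable minimal hypersurface, and Liu \cite{Liu1,Liu2} constructed area-minimising currents with fractal singular sets. More recently, Halavati and Spolaor \cite{HaSp} produced accumulating conical singularities, and De Lellis, Hirsch, Lihn and Spolaor \cite{DHLS} a singular point of infinite topology. In all of these works the irregularity enters through a metric which is not real analytic.

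The Euclidean case is much less well understood, see \cite{Liu1,Simon24}. There the regular part of a minimiser is real analytic, and as Liu points out in \cite{Liu1}, the classical examples all have subanalytic singular sets. This raises the question of whether the singular set of a Euclidean minimiser is always subanalytic. A positive answer would provide an analytic stratification of the singular set and would rule out Cantor sets. We show that the answer is negative, because the function $e^{-1/s^2}$ occurs.

\begin{thm}[Main theorem]
\label{main}
There are $\eps>0$ and a $26$-dimensional area-minimising integral current $T$ in Euclidean $\R^{52}$, with $\spt\partial T\subset\partial B_\eps$, such that
\[
\Sing T=(\ell\cup\Gamma)\cap B_\eps .
\]
Here $\ell$ is a line through the origin, and $\Gamma$ is the graph over $\ell$ of a $C^\infty$ map $g$ which vanishes only at $0$ and satisfies, for some $c>0$,
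\[
|g(s)|=(c+o(1))\,e^{-1/s^2}\qquad\text{as }s\to0 .
\]
No compact neighbourhood of $0$ in $\Sing T$ is bi-H\"older homeomorphic to a subanalytic set, or to a set definable in a polynomially bounded o-minimal structure.
\end{thm}

We complement this in two directions. Theorem \ref{towers} replaces the exponential by a tower of exponentials of any height. Theorem \ref{slag} gives a non-subanalytic singular set in every dimension $n\geq3$ and in codimension three. Hence singular sets of $n$-dimensional Euclidean minimisers are always subanalytic if and only if $n\leq2$.

The proof has two steps. First we construct a minimal hypersurface with an isolated conical singularity, following Caffarelli, Hardt and Simon \cite{CHS}. Their method can yield non-subanalytic supports, but the singular set is only a point. We choose the cone over $S^8\times S^{16}$, which has Jacobi fields of degrees $4$ and $7=2\cdot4-1$. This resonance forces a term $r^7\log r$ into the expansion of the hypersurface.

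Secondly, we take the product with a line and add a smooth algebraic sheet. Prescribing a singular set as the intersection of two sheets is the idea of Liu \cite{Liu1}. With two smooth sheets in an analytic metric it can only give analytic sets, as he observes. Our first sheet is singular, and the equation of the second is chosen so that it isolates the logarithm and equates it with $-1/s^2$.

We do not decide whether a Euclidean minimiser can have a fractal singular set: our examples are topologically simple. They are also sums of two sheets and have codimension greater than one, so the question of subanalyticity remains open for hypersurfaces.

\subsubsection*{Notation}
The open ball of radius $\eps$ about the origin is $B_\eps$, and $[A]$ is the current of integration over $A$. All currents have compact support unless they are restricted to a ball. On $(0,\infty)\times\Lambda$ we put $D=r\partial_r$. For a function on this space, $f=O(r^\delta)$ means that $f$ and each of its derivatives with respect to $D$ and $\Lambda$ is bounded by a multiple of $r^\delta$ as $r\to0$.

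\section{Preliminaries}

This section collects two ways of building new minimisers from old ones, the properties of subanalytic sets that our examples violate, and an existence result on conical ends.

\subsection{Area-minimising currents}

Our references are \cite{Federer} and \cite{HL}. An integral $n$-current $T$ in Euclidean space is \textbf{area-minimising} if $\M(T)\leq\M(T')$ for every integral current $T'$ with $\partial T'=\partial T$. We call it \textbf{$\R$-minimising} if this holds for every normal current $T'$ with $\partial T'=\partial T$. The restriction of an area-minimising current to almost every ball $B_\eps$ is again area-minimising. The \textbf{singular set} $\Sing T$ consists of the points of $\spt T\setminus\spt\partial T$ near which $\spt T$ is not a smooth $n$-dimensional submanifold.

A current calibrated by a constant form of comass one is $\R$-minimising. We use two such forms. The first is $\omega^p/p!$, which calibrates complex $p$-dimensional submanifolds. The second is the real part of $\Omega=dz_1\wedge dz_2\wedge dz_3$, which calibrates the \textbf{special Lagrangian} submanifolds of $\C^3$. These are the suitably oriented $3$-folds on which $\omega$ and $\operatorname{Im}\Omega$ vanish.

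The following inequality is a form of \cite[Lem.~2.1]{DHM}.

\begin{lem}
\label{pointwise}
Let $W,V$ be Euclidean spaces with $2\leq l=\dim W\leq n$, and let $\pi:W\oplus V\to V$ be the projection. Let $\psi$ be an $(n-l)$-form on $V$ of comass at most one. Then every unit simple $n$-vector $\xi$ in $W\oplus V$ satisfies
\[
|\pi_*\xi|+|(\vol_W\wedge\,\psi)(\xi)|\leq1 .
\]
\end{lem}
\begin{proof}
Let $A$ be the projection from the plane of $\xi$ to $W$. Choose an orthonormal basis $e_1,\dots,e_n$ of this plane with $A^*Ae_i=c_i^2e_i$, where $0\leq c_i\leq1$ and $c_i=0$ for $i>l$. On the plane we have $\pi^*\pi=1-A^*A$, so $|\pi_*\xi|=\prod_i(1-c_i^2)^{1/2}$. The vectors $e_{l+1},\dots,e_n$ lie in $V$, so
\[
|(\vol_W\wedge\,\psi)(\xi)|=c_1\cdots c_l\,|\psi(e_{l+1},\dots,e_n)| .
\]
The sum is at most $(1-c_1^2)^{1/2}(1-c_2^2)^{1/2}+c_1c_2\leq1$.
\end{proof}

\begin{prop}
\label{sum}
In the setting of Lemma \ref{pointwise}, let $S$ be an area-minimising $n$-current in $V$, let $R$ be an integral current in $V$ calibrated by $\psi$, and let $B$ be the unit ball of $W$. Then $T=S+[B]\times R$ is area-minimising in $W\oplus V$.
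\end{prop}
\begin{proof}
Let $T'$ be integral with $\partial T'=\partial T$. Since $\pi_\#T=S$, the current $\pi_\#T'$ has the same boundary as $S$, and so $\M(S)\leq\M(\pi_\#T')$. The form $\vol_W\wedge\,\psi$ is exact, vanishes on $S$ and calibrates $[B]\times R$. Hence $\M([B]\times R)=T'(\vol_W\wedge\,\psi)$. Integrating Lemma \ref{pointwise} over $T'$ gives
\[
\M(T)\leq\M(\pi_\#T')+T'(\vol_W\wedge\,\psi)\leq\M(T').\qedhere
\]
\end{proof}

We also need a special case of the product theorem of Morgan \cite{Morgan}.

\begin{prop}
\label{product}
Let $S$ and $S'$ be $\R$-minimising integral currents in $\R^d$ and $\R^{d'}$, where $\dim S'=d'-1\geq2$. Then $S\times S'$ is $\R$-minimising.
\end{prop}
\begin{proof}
Choose closed balls $K$ and $K'$ containing the supports. Let $m$ be the supremum of $S(\phi)$ over smooth exact forms $\phi$ of comass at most one on $K$. By the Hahn--Banach theorem there is a current in $K$ of mass $m$ which agrees with $S$ on exact forms. It has boundary $\partial S$, so $m\geq\M(S)$. The same holds for $S'$.

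Let $\phi$ and $\phi'$ be such forms for $S$ and $S'$. At each point, $\phi'$ is a multiple of the volume form of a hyperplane $W$. Thus $\phi\wedge\phi'$ has comass at most one on $K\times K'$ by Lemma \ref{pointwise}. A competitor $T'$ for $S\times S'$ can be retracted to $K\times K'$ without increasing its mass, and then $\M(T')\geq T'(\phi\wedge\phi')=S(\phi)S'(\phi')$. Taking suprema gives $\M(T')\geq\M(S)\M(S')=\M(S\times S')$.
\end{proof}

\subsection{Subanalytic sets}

A subset of $\R^d$ is \textbf{subanalytic} if it is locally the projection of a relatively compact set defined by finitely many real analytic equations and inequalities. Bounded subanalytic sets are stable under Boolean operations, closures, polynomial images and passing to connected components. We use the following two facts.

\begin{thm}[\cite{BM,DM}]
\label{subanalytic}
\begin{itemize}
\item[i)] If $A_1,A_2$ are compact subanalytic sets with $A_1\cap A_2=\{p\}$, then there are $c,m>0$ such that $\dist(x,A_1)\geq c|x-p|^m$ for all $x\in A_2$.
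\item[ii)] If $f:(0,\eps)\to(0,1)$ has subanalytic graph, then $f(r)=(c+o(1))r^m$ as $r\to0$, for some $c>0$ and some rational $m$.
\end{itemize}
The stability properties and statement i) also hold for the sets definable in any polynomially bounded o-minimal structure on the real field.
\end{thm}

\subsection{Elliptic equations on conical ends}

Let $\Lambda$ be a closed Riemannian manifold with Laplacian $\Delta\leq0$. A \textbf{conical equation} on $(0,\infty)\times\Lambda$ is one of the form
\begin{equation}
\label{conical}
\cP(w)=Lw+Q(w)=0,\qquad L=D^2+a_1D+a_0+a_2\Delta .
\end{equation}
Here the $a_i$ are real constants with $a_2>0$. The term $Q(w)$ is a smooth function of the point of $\Lambda$, of $w$, and of the first and second derivatives of $w$ with respect to $D$ and $\Lambda$. It is defined when these are small, is independent of $r$, and vanishes to second order at $w=0$. The next result is the method of \cite{CHS}, carried out in the weighted spaces of \cite{LM}.

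\begin{prop}
\label{existence}
Suppose that $w_0=O(r^\sigma)$ and $\cP(w_0)=O(r^\tau)$ with $\sigma,\tau>0$, and let $0<\delta<\tau$. Then there is a smooth solution $w$ of \eqref{conical} on some $(0,r_0)\times\Lambda$ with $w=w_0+O(r^\delta)$.

If $\iota$ is an isometry of $\Lambda$ such that the map $w\mapsto-w\circ\iota$ commutes with $\cP$ and fixes $w_0$, then $w$ can be chosen to be fixed by it as well.
\end{prop}
\begin{proof}
Let $\lambda_j$ be the eigenvalues of $-\Delta$, and put $p_j(z)=z^2+a_1z+a_0-a_2\lambda_j$. The real parts of the roots of the $p_j$ form a discrete set. After increasing $\delta$ slightly we may assume that it is not in this set. Then $|p_j(\delta+i\zeta)|$ is comparable to $1+\zeta^2+\lambda_j$, uniformly in $j$ and $\zeta\in\R$. Use $\log r$ as a coordinate and set $H^k_\delta=r^\delta H^k(\R\times\Lambda)$. By Fourier transform and expansion in eigenfunctions, $L:H^{k+2}_\delta\to H^k_\delta$ is an isomorphism. Fix $k>\dim\Lambda+2$.

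Put $w_\eps(r,\cdot)=w_0(\eps r,\cdot)$. Let $\chi(r)$ be a cut-off function equal to $1$ for $r\leq\frac12$ and to $0$ for $r\geq1$. On a small ball in $H^{k+2}_\delta$ consider the map
\[
h\longmapsto-L^{-1}\Big(\chi\big(\cP(w_\eps)+Q(w_\eps+h)-Q(w_\eps)\big)\Big).
\]
As $\cP$ commutes with dilations and $\delta<\tau$, we have $\|\chi\cP(w_\eps)\|_{H^k_\delta}\leq C\eps^\tau$. On $\{r\leq1\}$ the weighted norms dominate the unweighted ones, and $H^k$ is an algebra. Since $Q$ vanishes to second order, it follows that
\[
\big\|\chi\big(Q(w_\eps+h)-Q(w_\eps+h')\big)\big\|_{H^k_\delta}\leq C\big(\eps^\sigma+\|h\|+\|h'\|\big)\|h-h'\| ,
\]
where the norms on the right are those of $H^{k+2}_\delta$. For small $\eps$ the map is therefore a contraction of a fixed small ball. Its fixed point $h$ satisfies $\cP(w_\eps+h)=0$ for $r\leq\frac12$, and by uniqueness it inherits the symmetry.

By Sobolev embedding, $r^{-\delta}h$ is bounded and small in $C^3$. Hence the equation is uniformly elliptic at $w_\eps+h$. Schauder estimates for the differentiated equation, on unit segments of the cylinder, show that $w_\eps+h$ is smooth and that all its derivatives are bounded as $r\to0$. Now $h$ solves the linear elliptic equation
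\[
\Big(\int_0^1d\cP_{w_\eps+th}\,dt\Big)h=-\cP(w_\eps),
\]
whose coefficients have bounded derivatives. A second application of the Schauder estimates gives $h=O(r^\delta)$. It remains to undo the dilation.
\end{proof}

\section{Construction of non-subanalytic singular sets}

We begin with an approximate minimal hypersurface containing a logarithmic term. We correct it to an exact one and show that the result is minimising. Adding a second sheet then proves Theorem \ref{main}, and we close with further examples.

\subsection{Approximate solution}

Write points of $\R^{26}$ as $z=(x,y)\in\R^9\times\R^{17}$, and put $x=r\theta$ with $\theta\in S^8$. We denote the Euclidean gradient by $\partial$, and the gradient and Laplacian of $S^8$ by $\nabla$ and $\Delta$. For a positive function $U$, the hypersurface $\{|y|=U(x)\}$ is minimal exactly when
\begin{equation}
\label{mse}
\cM(U):=\Delta_{\R^9}U-\tfrac12\,\partial U\cdot\partial\log\big(1+|\partial U|^2\big)-\frac{16}{U}=0 .
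\end{equation}
The solution $U=\sqrt2\,r$ is the minimal cone over $S^8\times S^{16}$.

Put $U=\sqrt2\,r+v$. Up to cubic terms in $v$ we have $\log(1+|\partial U|^2)=\log3+l_1+l_2$, where
\[
l_1=\tfrac{2\sqrt2}{3}\,v_r,\qquad l_2=\tfrac13|\partial v|^2-\tfrac49v_r^2 .
\]
Hence $\cM(U)=Jv-q(v)$ up to cubic terms, with
\begin{align}
Jv&=\tfrac13v_{rr}+\frac8r\,v_r+\frac{\Delta v+8v}{r^2},\label{J}\\
q(v)&=\tfrac{\sqrt2}{2}\,\partial_rl_2+\tfrac12\,\partial v\cdot\partial l_1+\frac{4\sqrt2\,v^2}{r^3}.\label{q}
\end{align}
By scale invariance, $\cP(w)=3r\,\cM\big(r(\sqrt2+w)\big)$ is of the form \eqref{conical}, with $L=D^2+25D+48+3\Delta$.

Fix $e\in S^8$ and let $t=\theta\cdot e$. Let $P_j$ be the monic polynomial of degree $j$ in $t$ with $\Delta P_j=-j(j+7)P_j$. From $\Delta t^k=k(k-1)t^{k-2}-k(k+7)t^k$ we find
\begin{gather*}
P_4=t^4-\tfrac6{13}t^2+\tfrac3{143},\qquad
P_6=t^6-\tfrac{15}{17}t^4+\tfrac3{17}t^2-\tfrac1{221},\\
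P_8=t^8-\tfrac43t^6+\cdots .
\end{gather*}
In particular $P_4(\pm1)=\frac{80}{143}$ and $P_6(1)=\frac{64}{221}$ are positive.

\begin{prop}
\label{approx}
Let $\kappa_0=\frac{79\sqrt2}{37}\cdot\frac{16}{39}$. There is a polynomial $G(t)$ such that
\[
w_0=r^3P_4+r^6\big(\kappa_0P_6\log r+G\big)
\]
satisfies $\cP(w_0)=O(r^\tau)$ for every $\tau<9$.
\end{prop}
\begin{proof}
Put $p(\gamma)=\frac13\gamma(\gamma-1)+8\gamma+8$. By \eqref{J},
\[
J(r^\gamma P_j)=\big(p(\gamma)-j(j+7)\big)r^{\gamma-2}P_j .
\]
We have $p(4)=44=4\cdot11$ and $p(7)=78=6\cdot13$. So $J$ annihilates both $r^4P_4$ and $r^7P_6$. Differentiating in $\gamma$ gives
\begin{equation}
\label{Jlog}
J(r^7P_6\log r)=p'(7)\,r^5P_6=\tfrac{37}3\,r^5P_6 .
\end{equation}

For $v=r^4P_4$ we have
\[
l_1=\tfrac{8\sqrt2}3\,r^3P_4,\qquad l_2=r^6\big(\tfrac13|\nabla P_4|^2-\tfrac{16}9P_4^2\big).
\]
The three terms in \eqref{q} are then $\sqrt2\,r^5$ times
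\[
|\nabla P_4|^2-\tfrac{16}3P_4^2,\qquad\tfrac43|\nabla P_4|^2+16P_4^2,\qquad4P_4^2,
\]
and so
\[
q(r^4P_4)=\tfrac{\sqrt2}3\,r^5\big(44P_4^2+7|\nabla P_4|^2\big).
\]
Write $P_4^2=\sum_jb_jP_j$, where $j\in\{0,2,4,6,8\}$. Comparing the coefficients of $t^8$ and $t^6$ gives $b_8=1$ and $b_6=\frac43-\frac{12}{13}=\frac{16}{39}$. Since $|\nabla P_4|^2=\frac12\Delta(P_4^2)+44P_4^2$, we obtain
\[
q(r^4P_4)=r^5\sum_jc_jP_j,\qquad c_j=\tfrac{\sqrt2}3\big(352-\tfrac72j(j+7)\big)b_j .
\]
In particular $c_6=\frac{\sqrt2}3\cdot79\cdot\frac{16}{39}=\frac{37}3\kappa_0$. Set
\[
G=\sum_{j\neq6}\frac{c_j}{78-j(j+7)}\,P_j .
\]
Together with \eqref{Jlog} this gives $J(rw_0)=q(r^4P_4)$. Each remaining term of $\cP(w_0)$ is either at least cubic in $w_0$, or quadratic with at least one factor coming from $w_0-r^3P_4$. These terms and their derivatives are bounded by multiples of $r^9|\log r|$.
\end{proof}

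\subsection{Finding a nearby area-minimiser}

Apply Proposition \ref{existence} to $w_0$ with $\delta=8$. We obtain a positive smooth solution of \eqref{mse} on a punctured ball in $\R^9$, with
\begin{equation}
\label{expansion}
U=\sqrt2\,r+r^4P_4+r^7\big(\kappa_0P_6\log r+G\big)+O(r^9).
\end{equation}
Set $U(0)=0$, and define near the origin of $\R^{26}$
\[
\Phi=|y|^4-U(x)^4,\qquad E=\{\Phi<0\},\qquad\Sigma=\{\Phi=0\}.
\]
Then $\Sigma\setminus\{0\}$ is a smooth minimal hypersurface, and its tangent cone at $0$ is $\{|y|=\sqrt2|x|\}$.

The next statement is an instance of the theory of Hardt and Simon \cite{HS}. We give a direct proof by perturbing a sub-calibration of the kind used by De Philippis and Paolini \cite{DPP}.

\begin{prop}
\label{minimising}
For small $\eps>0$, the restriction $S_0$ of $\partial[E]$ to $B_\eps$ is $\R$-minimising.
\end{prop}
\begin{proof}
Consider first $\Phi_0=|y|^4-4|x|^4$, whose gradient vanishes only at $0$. With $\alpha=2|x|^2$ and $\beta=|y|^2$ we have $\Phi_0=\beta^2-\alpha^2$ and $\partial\Phi_0=4(-2\alpha x,\beta y)$. Therefore
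\begin{align*}
H_0:=\dv\frac{\partial\Phi_0}{|\partial\Phi_0|}
&=\frac{(2\alpha^3+\beta^3)(19\beta-22\alpha)+12\alpha^4-3\beta^4}{(2\alpha^3+\beta^3)^{3/2}}\\
&=\frac{2(\beta-\alpha)\big(8\beta^3-3\alpha\beta^2-3\alpha^2\beta+16\alpha^3\big)}{(2\alpha^3+\beta^3)^{3/2}} .
\end{align*}
The cubic factor is positive because $\alpha\beta^2+\alpha^2\beta\leq\alpha^3+\beta^3$. So $H_0$ is the product of $\Phi_0$ with a positive smooth function on $\R^{26}\setminus\{0\}$.

Now let $\nu=\partial\Phi/|\partial\Phi|$ and $H=\dv\nu$. We claim that near the origin
\begin{equation}
\label{sign}
H\,\Phi\geq0 .
\end{equation}
By \eqref{expansion} we have $U^4=4r^4+O(r^7)$. Thus $\Phi$ is $C^3$, also across $\{x=0\}$, and $\Phi_\lambda(z)=\lambda^{-4}\Phi(\lambda z)$ converges to $\Phi_0$ in $C^3$ on $\{\frac12\leq|z|\leq2\}$ as $\lambda\to0$. In particular $\nu$ is defined on a punctured ball, and $H_\lambda(z)=\lambda H(\lambda z)$ converges to $H_0$ in $C^1$ on this annulus. As $\Sigma$ is minimal, $H_\lambda$ vanishes wherever $\Phi_\lambda$ does.

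Fix a small $\eta>0$ so that $\partial H_0\cdot\partial\Phi_0>0$ on the part $K$ of the annulus where $|\Phi_0|\leq2\eta$. Then $\partial H_\lambda\cdot\partial\Phi_\lambda>0$ on $K$ for small $\lambda$. Let $|z|=1$. If $|\Phi_0(z)|\leq\eta$, a gradient line of $\Phi_\lambda$ of length at most $C\eta$ joins $z$ to $\{\Phi_\lambda=0\}$ inside $K$. Along it $H_\lambda$ and $\Phi_\lambda$ increase together, so they have the same sign at $z$. If $|\Phi_0(z)|\geq\eta$, the same follows from uniform convergence. This proves \eqref{sign}, say on $B_{2\eps}\setminus\{0\}$.

Let $E'$ be a set of finite perimeter which agrees with $E$ outside $\overline B_\eps$. The field $\nu$ is the outer unit normal on $\partial E$. It is bounded and $|H|\leq C/|z|$, so the origin does not contribute to the divergence theorem. Hence \eqref{sign} gives
\begin{equation}
\label{perimeter}
\Per(E';B_{2\eps})-\Per(E;B_{2\eps})\geq\int(1_{E'}-1_E)\,H\geq0 .
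\end{equation}

Finally let $S'$ be a normal current with $\partial S'=\partial S_0$. After a retraction we may assume that it lies in $\overline B_\eps$. Then $S'-S_0$ is the boundary of a top-dimensional current, whose density $u$ is of bounded variation and supported in $\overline B_\eps$. The sets $\{1_E+u>t\}$ with $0<t<1$ are admissible in \eqref{perimeter}. By the coarea formula,
\[
\M(S')+\Per(E;B_{2\eps}\setminus B_\eps)\geq\int_{B_{2\eps}}|\partial(1_E+u)|\geq\Per(E;B_{2\eps}),
\]
which says that $\M(S')\geq\M(S_0)$.
\end{proof}

\subsection{Adding a second sheet}

We first show that any algebraic slice of a minimiser, taken inside a subspace of small enough dimension, can be made part of a singular set.

\begin{prop}
\label{marking}
Let $S$ be an area-minimising $n$-current in $\R^d$ with $0\notin\spt\partial S$. Let $\Pi\subset\R^d$ be a linear subspace of dimension $p$, where $n\geq2p+2$. Let $F:\Pi\to\R^k$ be a polynomial map with $F(0)=0$. Then there is an area-minimising $n$-current $T$ in $\R^{d+n-p+2k}\supset\R^d$ with $0\notin\spt\partial T$, such that near the origin
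\[
\Sing T=\Sing S\cup\big(\spt S\cap F^{-1}(0)\big).
\]
\end{prop}
\begin{proof}
Let $V=\R^d\oplus i\Pi\oplus\C^k$. It contains the Hermitian space $(\Pi\oplus i\Pi)\oplus\C^k$. Let $X$ be the graph in this space of the complexification of $F$. It is a smooth complex submanifold of complex dimension $p$, and $X\cap\R^d=F^{-1}(0)$. Let $R$ be the current given by the part of $X$ over the unit ball. It is calibrated by the pull-back to $V$ of $\omega^p/p!$. Take $W=\R^{n-2p}$. By Proposition \ref{sum}, the current $T=S+[B]\times R$ is area-minimising in $W\oplus V$, which has the stated dimension.

The supports of the two summands meet in a subset of $\Pi$, which is $\mathcal H^n$-null. So there is no cancellation, and near the origin $\spt T=\spt S\cup(W\times X)$. Away from $\spt S\cap F^{-1}(0)$ only one summand is present locally, and $W\times X$ is smooth. Now let $z\in\spt S\cap F^{-1}(0)$. If $\spt T$ were an $n$-manifold near $z$, it would agree there with the $n$-manifold $W\times X$ which it contains. Then $\spt S$ would lie in $\Pi$ near $z$, which is impossible since $p<n$. Hence $z\in\Sing T$.
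\end{proof}

Put $a=P_4(1)>0$ and $\kappa=\kappa_0P_6(1)>0$. The polynomial we use is
\begin{equation}
\label{f}
f(\rho,\eta,s)=\sqrt2\,s^2\big(\eta-\sqrt2\,\rho-a\rho^4\big)+\kappa\rho^6\eta .
\end{equation}

\begin{lem}
\label{zeros}
There are $C^\infty$ functions $\varrho(s)$ and $\upsilon(s)$ near $0$, which vanish at $0$ and satisfy
\[
\varrho(s)=(c_0+o(1))\,e^{-1/s^2},\qquad\upsilon(s)=(\sqrt2+o(1))\,\varrho(s)
\]
for some $c_0>0$, with the following property. Near the origin of $\R^3$, the solutions of
\[
|\eta|=U(\rho e),\qquad f(\rho,\eta,s)=0
\]
are exactly the points $(0,0,s)$ and $(\varrho(s),\upsilon(s),s)$.
\end{lem}
\begin{proof}
If $\rho=0$, then $\eta=0$ and $s$ is arbitrary. Let $\rho\neq0$ be small, let $|\eta|=U(\rho e)$, and write $u=\eta-\sqrt2\rho-a\rho^4$. By \eqref{expansion} we have $U(\rho e)=\sqrt2|\rho|+a\rho^4+o(\rho^4)$, so $|\eta|>\sqrt2|\rho|$.

If $\eta<0$, then $u<0$ and so $f<0$. If $\eta>0$ and $\rho<0$, then $u>0$ and so $f>0$. There remains the case $\rho,\eta>0$, in which \eqref{expansion} gives
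\[
u=\rho^7\big(\kappa\log\rho+G(1)+O(\rho^2)\big),\qquad\eta=\sqrt2\,\rho\,\big(1+O(\rho^3)\big).
\]
Thus $f=0$ holds if and only if $s\neq0$ and
\begin{equation}
\label{relation}
\frac1{s^2}=-\frac{\sqrt2\,u}{\kappa\rho^6\eta}=\log\frac1\rho-\frac{G(1)}\kappa+O(\rho^2).
\end{equation}
As a function of $\tau=\log(1/\rho)$, the right hand side is $\tau-G(1)/\kappa$, up to an error which decays exponentially with all its derivatives. For large $\tau$ it therefore has a smooth inverse $\Psi$, with $\Psi(\sigma)=\sigma+G(1)/\kappa+o(1)$ and with bounded derivatives of every positive order. The unique small solution of \eqref{relation} is $\varrho(s)=\exp(-\Psi(s^{-2}))$, and we put $\upsilon(s)=U(\varrho(s)e)$.

This gives the stated asymptotics. All $\tau$-derivatives of $U(e^{-\tau}e)$ are bounded by multiples of $e^{-\tau}$. Hence the $j$-th derivatives of $\varrho$ and $\upsilon$ are bounded by $C_j|s|^{-3j}e^{-1/s^2}$, and both functions extend smoothly by zero to $s=0$.
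\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{minimising} and \ref{product}, the $26$-current $S=S_0\times[-1,1]$ is area-minimising in $\R^{27}$. Near the origin its support is $\Sigma\times\R$ and its singular set is the line $\ell=\{0\}\times\R$. Fix a unit vector $e'\in\R^{17}$ and let
\[
\Pi=\{(\rho e,\eta e',s):(\rho,\eta,s)\in\R^3\}.
\]
Apply Proposition \ref{marking} with $F=f$. We obtain an area-minimising current in dimension $27+26-3+2=52$. By Lemma \ref{zeros}, its singular set near the origin is the union of $\ell$ and the graph $\Gamma$ of $g(s)=(\varrho(s)e,\upsilon(s)e')$. Its restriction $T$ to a suitable small ball $B_\eps$ has the required form, with $c=\sqrt3\,c_0$.

For the last assertion, let $K$ be a compact neighbourhood of $0$ in $\Sing T$. Suppose that $h:K\to A$ is a homeomorphism onto a subanalytic set, and that $h$ and $h^{-1}$ are H\"older with exponent $\gamma>0$. For small $s>0$ the points $(0,s)$ and $(g(s),s)$ lie in two distinct components of $K\setminus\{0\}$. Let $A_1$ and $A_2$ be the closures of the images of these components. They are compact subanalytic sets which meet only in $h(0)$. For $x_s=h(g(s),s)\in A_2$ we have
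\[
\dist(x_s,A_1)\leq Ce^{-\gamma/s^2},\qquad|x_s-h(0)|\geq C^{-1}s^{1/\gamma}.
\]
This contradicts Theorem \ref{subanalytic} i) as $s\to0$. The argument in a polynomially bounded o-minimal structure is the same.
\end{proof}

\subsection{Further examples}

\subsubsection*{Faster contact}

The output $\rho$ of Lemma \ref{zeros} can be used as the input $s$ for another copy of $\Sigma$. Write $\exp_k$ for the $k$-fold iterate of the exponential function.

\begin{thm}
\label{towers}
For every $k\geq1$ there is an area-minimising integral current of dimension $25k+1$ in $\R^{51k+1}$, without boundary near $0$, whose singular set near $0$ has the form $Z\cup\gamma((-\eps,\eps))$. Here $Z$ is closed, $\gamma$ is a $C^\infty$ embedded curve with $\gamma(0)=0$, and
\[
0<\dist(\gamma(s),Z)\leq\frac1{\exp_k(1/|s|)}\qquad\text{for small }s\neq0 .
\]
\end{thm}
\begin{proof}
By Proposition \ref{product}, the current $S=S_0^k\times[-1,1]$ is area-minimising in $\R^{26k+1}$. Near the origin, its singular set is the set $Z$ of points of $\Sigma^k\times\R$ at which at least one of the $k$ factors is at the vertex. Let $\Pi$ consist of the points $(\rho_1e,\eta_1e',\dots,\rho_ke,\eta_ke',s)$. Put $\rho_0=s$ and
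\[
F_j=f(\rho_j,\eta_j,\rho_{j-1}),\qquad1\leq j\leq k .
\]
Proposition \ref{marking} applies with $p=2k+1$. A point of $\spt S\cap\Pi$ outside $Z$ has $\rho_j\neq0$ for $1\leq j\leq k$. By Lemma \ref{zeros} it lies in $F^{-1}(0)$ exactly when $s\neq0$, $\rho_j=\varrho(\rho_{j-1})$ and $\eta_j=\upsilon(\rho_{j-1})$ for all $j$. These equations define a smooth graph $\gamma$ over the $s$-axis.

We have $\dist(\gamma(s),Z)\leq(\rho_k^2+\eta_k^2)^{1/2}\leq2\rho_k$. Since $2\varrho(s)\leq e^{-1/|s|}$ for small $s$, induction gives $2\rho_j\leq1/\exp_j(1/|s|)$.
\end{proof}

\subsubsection*{The lowest dimension}

In dimension three we use an irrational rate in place of the logarithm. The model is the torus cone of Harvey and Lawson \cite{HL}. For the general theory of special Lagrangians with conical singularities see \cite{Joyce}.

\begin{thm}
\label{slag}
There is a special Lagrangian integral $3$-current in $\C^3$, without boundary near $0$, whose singular set near $0$ consists of four arcs issuing from $0$ and is not subanalytic at $0$. Consequently, for every $n\geq3$ there is an area-minimising $n$-current in $\R^{n+3}$ whose singular set is not subanalytic.
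\end{thm}
\begin{proof}
Let $\Lambda=\{\varphi\in(\R/2\pi\mathbb Z)^3:\sum_j\varphi_j=0\}$ with its flat metric. For a small function $w(r,\varphi)$, write its gradient along $\Lambda$ as $(w_1,w_2,w_3)$, where $\sum_jw_j=0$. Define a map into $\C^3$ by
\begin{equation}
\label{param}
z_j=r\sqrt{1+w_j}\;\exp\big(i\varphi_j-\tfrac i6(2w+Dw)\big).
\end{equation}
It is an embedding, because $|z|^2=3r^2$ and $\varphi_j=\arg z_j-\frac13\arg(z_1z_2z_3)$, where the last argument is taken close to zero.

With $\rho=r^2$ and $u=\rho w$ we have $|z_j|^2=\rho+u_j$ and $\arg z_j=\varphi_j-\frac13u_\rho$. The form $2\omega=\sum_jd|z_j|^2\wedge d\arg z_j$ thus pulls back to
\[
du_\rho\wedge d\rho+\sum_jdu_j\wedge d\varphi_j=d(du)=0 ,
\]
so the image is Lagrangian.

For $w=0$ the pull-back of $\Omega$ is real and nowhere zero. Divide the pull-back for general $w$ by this form, and let $\Theta(w)$ be the argument of the quotient. The image is special Lagrangian when $\Theta(w)=0$. To linearise, write $\Omega=z_1z_2z_3\bigwedge_jd\log z_j$. To first order in $w$,
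\[
\log z_j=\big(\log r-\tfrac i6(2w+Dw)\big)+i\big(\varphi_j-\tfrac i2w_j\big),
\]
and so to first order
\[
\Theta(w)=-\tfrac12(2w+Dw)-\tfrac16D(2w+Dw)-\tfrac12\Delta w .
\]
Hence $\cP=-6\Theta$ is of the form \eqref{conical}, with $L=D^2+5D+6+3\Delta$.

Replacing $w(r,\varphi)$ by $-w(r,-\varphi)$ replaces $z(r,\varphi)$ by $\overline{z(r,-\varphi)}$. This operation therefore commutes with $\cP$. It fixes
\[
w_0=r^\mu\sin2\varphi_1,\qquad\mu=\tfrac12\big(\sqrt{33}-5\big)>0 .
\]
As $\Delta\sin2\varphi_1=-\frac83\sin2\varphi_1$ and $\mu^2+5\mu=2$, we have $Lw_0=0$ and $\cP(w_0)=O(r^{2\mu})$. Proposition \ref{existence} yields a solution $w=w_0+O(r^{3\mu/2})$ which is odd in $\varphi$.

Let $N$ be the image of \eqref{param} for small $r$. It has finite volume, and the area of its cross-section at radius $r$ tends to zero with $r$. So $[N]$ is an integral current with no boundary at the origin. Both $N$ and $\R^3\subset\C^3$, suitably oriented, are calibrated by $\operatorname{Re}\Omega$. Hence so is $T=[N]+[\R^3\cap B_1]$.

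Complex conjugation acts on $N$ by $\varphi\mapsto-\varphi$. Thus $N\cap\R^3$ consists of the four arcs on which $\varphi=-\varphi$. Exactly as in the proof of Proposition \ref{marking}, $\Sing T$ is near the origin the union of these arcs and $\{0\}$. On each arc we have $\varphi_1\in\{0,\pi\}$, so that
\[
|z|^2=3r^2,\qquad z_1^2-z_2^2=r^2(w_1-w_2)=(2+o(1))\,r^{2+\mu}.
\]
If $\Sing T$ were subanalytic at $0$, then so would be each arc, and $z_1^2-z_2^2$ would be a subanalytic function of $r$ along it. Since $\mu$ is irrational, this contradicts Theorem \ref{subanalytic} ii).

For $n>3$ take $T\times[-1,1]^{n-3}$. It is special Lagrangian in $\C^n$ and lies in $\C^3\times\R^{n-3}$. Its singular set meets $\C^3\times\{0\}$ in $\Sing T$, and so it is not subanalytic.
\end{proof}

\end{document}
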